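\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1.1in]{geometry}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Lap}{\Delta}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Log}{Log}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[Scattering Matrix and Lower Bounds for Resonances]{Scattering Matrix on Cones and Optimal Lower Bounds for Resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the resonances of Schr\"odinger operators with bounded, compactly supported potentials. In even dimension $n$, we show that every nonzero real potential has at least $cR^n$ resonances of modulus at most $R$ on most sheets of the logarithmic cover. Hence Vodev's upper bound is attained by every such potential. We then prove the conjectured bound $cR^n$ on each fixed sheet for large classes of potentials. In odd dimensions these include the potentials which jump to zero across the boundary of a smooth convex domain. Finally, we prove a Weyl law for the resonances of every radial potential, on $\RR^n$ and on any product cone.
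\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the number of resonances of the Schr\"odinger operator
$$\Lap+V$$
in dimension $n\geq2$, where $\Lap$ is the positive Laplacian and $V$ is bounded with compact support. Resonances are the poles of the meromorphic continuation of
$$(\Lap+V-\lambda^2)^{-1}.$$
They take the place of eigenvalues when waves can escape to infinity, and they record the frequencies and decay rates of those waves.

We regard the continuation as defined on the logarithmic cover $\Lambda$ of $\CC\setminus\{0\}$, whose sheets are $\Lambda_m=\{m\pi<\arg\lambda<(m+1)\pi\}$. The physical sheet is $\Lambda_0$. Let $\cN_m(R)$ be the number of resonances in $\Lambda_m$ with $1\leq|\lambda|\leq R$, counted with multiplicity. On $\RR^n$ with $n$ odd, $\cN_1$ is the usual counting function up to a constant, and Zworski \cite{Zwo89b} proved that $\cN_1(R)\leq CR^n$. For $n$ even there are infinitely many sheets, and one also considers the number $\cN(R,A)$ of resonances with $|\lambda|\leq R$ and $|\arg\lambda|\leq A$. Vodev \cite{Vod94a,Vod94b} proved that
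\begin{equation}\label{vodev}
\cN(R,A)\leq CA\big(R^n+(\log A)^n\big),\qquad R,A>1.
\end{equation}

It is a long-standing question whether the power $R^n$ is attained by \emph{every} nonzero real potential. In odd dimensions this is a conjecture of Zworski, see \cite{Zwo17}. Reality is needed, since Christiansen \cite{Chr06} found complex potentials without resonances. The lower bounds known to us for arbitrary real potentials are much weaker. For smooth $V$, S\'a Barreto showed that $\limsup\cN_1(R)/R>0$ in odd dimensions \cite{SB01}, and obtained a bound of nearly logarithmic size in even dimensions \cite{SB99}; see also \cite{Chr19}. Growth of order $n$ is known for generic potentials \cite{Chr05,CH05,CH10,DV14}.

Our first theorem answers the question for Vodev's counting function:

\begin{theorem}\label{thm1}
Let $n$ be even and let $V\in L^\infty_c(\RR^n;\RR)$ be nonzero. For every $\epsilon>0$ there are $c,R_0>0$ such that, for each $R\geq R_0$,
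$$\cN_m(R)\geq cR^n$$
for all but at most $\epsilon R^{n-1}$ of the integers $|m|\leq e^{cR}$. In particular, there is $c>0$ such that for large $R$,
\begin{equation}\label{sharp}
\cN(R,A)\geq cAR^n\qquad\text{whenever } R^{n-1}\leq A\leq e^{cR}.
\end{equation}
\end{theorem}

In this range of $A$, the bounds \eqref{vodev} and \eqref{sharp} agree up to a constant. We also obtain the optimal bound on a fixed sheet, under combinations of the following conditions.
\begin{itemize}
\item[(S)] \emph{Symmetry:} $V(-x)=V(x)$.
\item[(O)] \emph{Outer sign:} for one choice of sign and some bounded open set $U$, possibly empty, $\pm V\geq0$ outside $U$ and $\pm V\geq c>0$ near $\partial U$.
\item[(J)] \emph{Jump:} $V=q\mathbf 1_\Omega$, where $\Omega$ is a smooth bounded domain whose outer normal satisfies $x\cdot\mathbf n>0$, and $q\in C^1(\overline\Omega)$ has no zero on $\partial\Omega$.
\end{itemize}

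\begin{theorem}\label{thm2}
Let $V\in L^\infty_c(\RR^n;\RR)$ be nonzero. Then $\cN_m(R)\geq cR^n$ for some $c>0$ and all large $R$ in each of the following cases:
\begin{enumerate}
\item $n$ is even, $m\neq0$, and $V$ satisfies \emph{(S)} or \emph{(O)};
\item $n$ is odd, $m=1$, and $V$ satisfies both \emph{(S)} and \emph{(O)};
\item $n$ is odd, $m=1$, and $V$ satisfies \emph{(J)}.
\end{enumerate}
\end{theorem}

The closest earlier results concern potentials of one sign. For these, Christiansen and Hislop \cite{CH15} proved that $\limsup\log\cN_m(R)/\log R=n$ in even dimensions. In odd dimensions, Lax--Phillips \cite{LP69} and Vasy \cite{Vas97} obtained $cR^{n-1}$ resonances. We stress that the bound on a fixed sheet for an \emph{arbitrary} real potential, and with it the full conjecture in odd dimensions, is not proved here.

For radial potentials we need no further condition, and we find the asymptotics. The natural setting is a product cone $C(N)=\RR_+\times N$ with metric $dr^2+r^2g_N$, where $N$ is a closed manifold of dimension $n-1$. Let $c_N=(2\pi)^{1-n}\omega_{n-1}\operatorname{Vol}(N)$ be its Weyl constant, $\omega_{n-1}$ being the volume of the unit ball in $\RR^{n-1}$. Put
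\begin{equation}\label{defh}
h(z)=\Re\sqrt{1-z^2}+\log\left|\frac{z}{1+\sqrt{1-z^2}}\right|,\qquad \Re\sqrt{1-z^2}\geq0,
\end{equation}
and $h_+=\max(h,0)$.

\begin{theorem}\label{thm3}
Let $V=V(r)$ be a bounded, possibly complex-valued potential on $C(N)$, and let $a\in(0,\infty)$ be the maximum of $r$ on its support. Then for $m=\pm1$, as $R\to\infty$,
$$\cN_m(R)\sim\frac{n(n-1)c_N}{\pi}\,(aR)^n\int_{\Im z>0}\frac{h_+(z)}{|z|^{n+2}}\,dx\,dy .$$
On $\RR^n$ with $n$ even, this holds for every $m\neq0$.
\end{theorem}

This is the analogue of Zworski's theorem on the line \cite{Zwo87}. On $\RR^n$ with $n$ odd, it was proved in \cite{Zwo89a} for $V\in C^2([0,a])$ with $V(a)\neq0$, and the constant was identified by Stefanov \cite{Ste06}. That hypothesis excludes all smooth potentials.

The mode-by-mode computation of Yang \cite{Yan20} shows that the scattering matrix of a product cone is
$$S_0=-ie^{-i\pi\nu},\qquad \nu=\sqrt{\Lap_N+\left(\tfrac{n-2}{2}\right)^2},$$
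and identifies it with the diffraction coefficient of Cheeger--Taylor \cite{CT82}. The same operator appears under rotations of the frequency. A half turn of $\lambda$ brings in $S_0^{-2}$, which reduces all sheets to one operator $F(\lambda)$ on the physical sheet. A quarter turn brings in $S_0^{-1}$, which locates the eigenvalues of $F$ at imaginary frequency. The main new step is Proposition \ref{growth}: for every nonzero real $V$, the polynomially small phase shifts at real frequency force exponentially large eigenvalues at imaginary frequency.

The paper is arranged in the following way. Section 2 expresses the resonances on each sheet as zeros of a determinant, and Section 3 estimates the phase shifts. In Section 4 we prove the growth statement. Theorems \ref{thm1} and \ref{thm2} are deduced from it in Sections 5 and 6. Section 7 treats radial potentials.

\section{Scattering Matrix and Monodromy on Cones}

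In this section we describe how the free resolvent changes from sheet to sheet. Let $\varphi_j$ be a real orthonormal eigenbasis of $\nu$, with eigenvalues $\nu_j$ in increasing order. Fix $a$ so that $V$ is supported in $B=\{r\leq a\}$, and let $G(\lambda)$ be the compression to $L^2(B)$ of the Friedrichs resolvent $(\Lap-\lambda^2)^{-1}$. Its kernel is
\begin{equation}\label{kernel}
\frac{i\pi}{2}(rr')^{-\frac{n-2}{2}}\sum_jJ_{\nu_j}(\lambda r_<)H^{(1)}_{\nu_j}(\lambda r_>)\varphi_j(\theta)\varphi_j(\theta'),
\end{equation}
where $r_<=\min(r,r')$ and $r_>=\max(r,r')$. It continues to a holomorphic family of compact operators on $\Lambda$, see \cite{BY20}.

\begin{definition}[Resonances]
A point $\lambda\in\Lambda$ is a \emph{resonance} if $I+VG(\lambda)$ is not invertible. Its multiplicity is its algebraic multiplicity as a characteristic value of this family.
\end{definition}

This agrees with the description by poles of the resolvent \cite[Section 3.4 and Appendix C.4]{DZ19}. Define the trace class operator $E(\lambda):L^2(N)\to L^2(B)$ by
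$$E(\lambda)\varphi_j=r^{-\frac{n-2}{2}}J_{\nu_j}(\lambda r)\varphi_j .$$
Let $E^t$ be its transpose for the bilinear pairings, so that $E^t=E^*$ when $\lambda>0$.

\begin{lemma}[Monodromy of the Resolvent]\label{monodromy}
For every integer $m$,
$$G(e^{im\pi}\lambda)=G(\lambda)-i\pi E(\lambda)w_m(\nu)E(\lambda)^t,\qquad w_m(\nu)=\frac{1-e^{2\pi im\nu}}{1-e^{2\pi i\nu}},$$
where $w_m(\nu)=m$ at integer values of $\nu$.
\end{lemma}

\begin{proof}
By \cite[10.11]{DLMF}, $J_\nu(e^{i\pi}x)=e^{i\pi\nu}J_\nu(x)$ and $H_\nu^{(1)}(e^{i\pi}x)=-e^{-i\pi\nu}H^{(2)}_\nu(x)$. Since $H^{(2)}_\nu=2J_\nu-H^{(1)}_\nu$, substitution in \eqref{kernel} gives the case $m=1$. Each further half turn inserts a factor $e^{2\pi i\nu}=-S_0^{-2}$ between $E$ and $E^t$. Summing the geometric progression gives the general case.
\end{proof}

Wherever $I+VG(\lambda)$ is invertible, we set
$$T(\lambda)=(I+VG(\lambda))^{-1}V,\qquad F(\lambda)=-i\pi E(\lambda)^tT(\lambda)E(\lambda).$$
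For $\lambda>0$, the operator $I+F$ is the scattering matrix of $\Lap+V$ relative to that of the cone. Lemma \ref{monodromy} gives
\begin{equation}\label{factor}
I+VG(e^{im\pi}\lambda)=(I+VG(\lambda))\big(I-i\pi TEw_m(\nu)E^t\big).
\end{equation}
Thus $e^{im\pi}\lambda$ is a resonance exactly when $\lambda$ is a zero of $\det(I+F(\lambda)w_m(\nu))$, and the multiplicities agree. On $\RR^n$ this description is known, see \cite{CH16}.

On $\RR^n=C(S^{n-1})$, the operator $\nu$ equals $l+\frac{n-2}{2}$ on spherical harmonics of degree $l$. Hence
\begin{equation}\label{S0}
S_0=(-i)^{n-1}\Pi,\qquad (\Pi f)(\theta)=f(-\theta).
\end{equation}
If $n$ is even, or if $m=1$, the resonances on $\Lambda_m$ therefore correspond to the zeros of $D(\cdot,m)$ on $\Lambda_0$, where
$$D(\lambda,z)=\det(I+zF(\lambda)).$$

\section{Phase Shifts at High Energy}

From here to the end of Section 6 we work on $\RR^n$, with $V$ real and nonzero. We use the standard estimate \cite{Agm75}
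$$\|G(\lambda)\|\leq C|\lambda|^{-1},\qquad 0\leq\arg\lambda\leq\pi,\quad|\lambda|\geq1.$$
It gives $\lambda_0\geq1$ such that $T(\lambda)=V+O(|\lambda|^{-1})$ in the closed physical sheet for $|\lambda|\geq\lambda_0$. For such $\lambda$, let $F_j(\lambda)$ be the eigenvalues of $F(\lambda)$ in order of decreasing modulus.

If $V$ satisfies (S), then $F$ commutes with $\Pi$. In that case the results of this section and the next also hold for the restriction of $F$ to the even functions, or to the odd functions, and we prove these versions at the same time.

\begin{lemma}[Decay of the Eigenvalues]\label{decay}
For $\Im\lambda\geq0$, $|\lambda|\geq\lambda_0$, we have $|F_j(\lambda)|\leq\exp(C|\lambda|-cj^{1/(n-1)})$. Consequently, for $t\geq1$,
\begin{align}
\sum_j\min(1,t|F_j(\lambda)|)&\leq C(|\lambda|+\log t)^{n-1},\label{rank}\\
\sum_j\log(1+t|F_j(\lambda)|)&\leq C(|\lambda|+\log t)^{n}.\label{upper}
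\end{align}
\end{lemma}

\begin{proof}
By \cite[10.14.4]{DLMF}, $|J_\nu(x)|\leq|x/2|^\nu e^{|\Im x|}/\Gamma(\nu+1)$. Using $\Gamma(\nu+1)\geq y^\nu e^{-y}$ with $y=e|x|/2$, we get $|J_\nu(x)|\leq e^{3|x|-\nu}$. The vectors $E\varphi_j$ are orthogonal and $\nu_j\geq cj^{1/(n-1)}-C$. So the singular values $s_j$ of $F$ satisfy the stated bound. Weyl's inequality $|F_j|^j\leq s_1\cdots s_j$ transfers it to the eigenvalues. In \eqref{rank} and \eqref{upper}, the terms with $j>C'(|\lambda|+\log t)^{n-1}$ add up to $O(1)$ if $C'$ is large, and we estimate the others one by one.
\end{proof}

The next lemma is a weak form, valid for bounded potentials, of a theorem of Bulger and Pushnitski \cite{BP12}.

\begin{lemma}[Number of Phase Shifts]\label{shifts}
For large real $\lambda$, the operator $I+F(\lambda)$ is unitary, and
$$\|F(\lambda)\|\leq C\lambda^{-1},\qquad\sum_j|F_j(\lambda)|\leq C\lambda^{n-2}.$$
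Moreover, there is $c_1>0$ such that at least $c_1\lambda^{n-1}$ eigenvalues have modulus at least $c_1/\lambda$.
\end{lemma}

\begin{proof}
From \eqref{kernel}, $G-G^*=i\pi EE^*$. Together with $T-T^*=-T^*(G-G^*)T$, this gives $F+F^*+F^*F=0$. As $F$ is compact, $I+F$ is unitary. The same identity gives $\|E\|^2\leq C/\lambda$. The kernel of $EE^*$ is $K(x-y)$, where
$$K(x)=c\lambda^{n-2}\int_{S^{n-1}}e^{i\lambda\theta\cdot x}d\theta
=c'\lambda^{\frac{n-3}{2}}|x|^{-\frac{n-1}{2}}\Big(\cos\big(\lambda|x|-\tfrac{n-1}{4}\pi\big)+O\big((1+\lambda|x|)^{-1}\big)\Big)$$
with $c,c'>0$. In particular $\|E\|_{HS}^2\leq C\lambda^{n-2}$, and the two upper bounds follow.

Let $F^0=-i\pi E^*VE$. Then $\|F-F^0\|_{HS}\leq C\lambda^{-1}\|E\|\|E\|_{HS}\leq C\lambda^{(n-5)/2}$. By the Riemann--Lebesgue lemma,
$$\lambda^{3-n}\|F^0\|_{HS}^2=\pi^2\lambda^{3-n}\iint V(x)V(y)K(x-y)^2\,dx\,dy\longrightarrow c''\iint\frac{V(x)V(y)}{|x-y|^{n-1}}\,dx\,dy .$$
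The limit is a positive multiple of $\int|\widehat V(\xi)|^2|\xi|^{-1}d\xi$. Hence $\|F\|_{HS}^2\geq c\lambda^{n-3}$. Under (S), the same holds on each eigenspace of $\Pi$, because
$$\Tr\big(\Pi(F^0)^*F^0\big)=\pi^2\iint V(x)V(y)K(x-y)K(x+y)\,dx\,dy=o(\lambda^{n-3}).$$
This is again the Riemann--Lebesgue lemma, in polar coordinates for $x-y$ and $x+y$.

Since $F$ is normal, $\sum|F_j|^2\geq c\lambda^{n-3}$. The eigenvalues of modulus below $c_1/\lambda$ contribute at most $Cc_1\lambda^{n-3}$ to this sum, and each of the others contributes at most $C\lambda^{-2}$. We finish by taking $c_1$ small.
\end{proof}

\section{Growth at Imaginary Frequency}

In this section we show that a sheet with few resonances has a small determinant, while the eigenvalues of $F$ cannot all be small. Both facts come from one uniqueness lemma.

We use the following compactness theorem \cite[Theorem 4.1.9]{Hor}. Let $u_k$ be subharmonic functions on a connected open set, locally uniformly bounded above. Either $u_k\to-\infty$ locally uniformly, or a subsequence converges in $L^1_\loc$ to a subharmonic function $u$. Along such a subsequence,
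\begin{equation}\label{hartogs}
\limsup_k\ \sup_Ku_k\leq\sup_Ku\qquad\text{for every compact }K.
\end{equation}
Subharmonic limits of scattering determinants were used in \cite{DV14}, and their arguments along the real axis in \cite{Chr17}.

\begin{lemma}[Small Cauchy Data]\label{cauchy}
Let $\Sigma=\{0<\arg\zeta<\alpha\}$ with $\alpha=\pi/2$ or $\pi$, and let $b_k\to\infty$, $\delta_k\to0$. Let $f_k$ be holomorphic on $\Sigma\cap\{|\zeta|>\delta_k\}$ and near $[1,2]$. Assume that
\begin{enumerate}
\item $\log|f_k|\leq O(b_k)$ on every bounded set;
\item $f_k=e^{\phi_k}$ on $[1,2]$, where $\phi_k$ is continuous and $\sup|\phi_k|=o(b_k)$.
\end{enumerate}
If $f_k$ has $o(b_k)$ zeros in every bounded subset of $\Sigma$, then
\begin{equation}\label{small}
\log|f_k|\leq o(b_k)\quad\text{on every compact subset of }\Sigma.
\end{equation}
If \eqref{small} holds, then $b_k^{-1}\log|f_k|\to0$ in $L^1_\loc(\Sigma)$.
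\end{lemma}

\begin{proof}
Let
$$g_k(\zeta)=\frac1{2\pi i}\int_1^2\frac{\phi_k(t)}{t-\zeta}\,dt .$$
Then $|g_k|\leq o(b_k)(1+|\log|\Im\zeta||)$, and $g_k$ jumps by $\phi_k$ across $(1,2)$. Let $\Sigma'$ be the union of $\Sigma$ and the disc with diameter $(1,2)$. Define $\tilde f_k=f_ke^{-g_k}$ in $\Sigma$ and $\tilde f_k=e^{-g_k}$ in the lower half of the disc. The boundary values agree, so $\tilde f_k$ is holomorphic across $(1,2)$.

The functions $u_k=b_k^{-1}\log|\tilde f_k|$ are subharmonic. Their positive parts are bounded in $L^1_\loc(\Sigma')$, so they are locally uniformly bounded above. They tend to zero in the lower half disc. Thus the sequence is precompact in $L^1_\loc(\Sigma')$, and each limit $u$ vanishes on that half disc.

Under the hypothesis on the zeros, $u$ is harmonic, hence zero, and \eqref{hartogs} gives \eqref{small}. Under \eqref{small} we have $u\leq0$, so $u=0$ by the maximum principle.
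\end{proof}

\begin{proposition}[Sheets with Few Resonances]\label{few}
Let $\rho_k\to\infty$, and let $m_k$ be integers with $\log(1+|m_k|)=o(\rho_k)$. Suppose that for every $L$ the function $D(\cdot,m_k)$ has $o(\rho_k^n)$ zeros in $\Lambda_0\cap\{\lambda_0\leq|\lambda|\leq L\rho_k\}$. Then
$$\log|D(i\rho_kt,m_k)|\leq o(\rho_k^n)$$
locally uniformly in $t>0$.
\end{proposition}

\begin{proof}
Let $\lambda$ be large and real, and let $z\in\RR\setminus(0,1)$. Since $|1+F_j|=1$,
\begin{equation}\label{modulus}
|1+zF_j|^2=1+z(z-1)|F_j|^2\geq1.
\end{equation}
Also $|F_j|<1$, so $F_j$ is real only when it is zero. Hence the spectrum of $I+zF$ avoids $(-\infty,0]$, and $\Tr\Log(I+zF(\lambda))$ is a continuous logarithm of $D(\lambda,z)$. We have $|\Log(1+zF_j)|\leq C\log(2+|z|)\min(1,|zF_j|)$. By \eqref{rank},
\begin{equation}\label{logbound}
|\Tr\Log(I+zF(\lambda))|\leq C\big(\lambda+\log(2+|z|)\big)^{n-1}\log(2+|z|).
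\end{equation}
Now apply Lemma \ref{cauchy} with $\alpha=\pi$, $b_k=\rho_k^n$ and $f_k(\zeta)=D(\rho_k\zeta,m_k)$. Its two assumptions follow from \eqref{upper} and \eqref{logbound}.
\end{proof}

We measure the size of the eigenvalues at imaginary frequency by
$$Q(\kappa)=\prod_j\big(1+|F_j(i\kappa)|\big),\qquad\kappa\geq\lambda_0.$$

\begin{proposition}[Growth of the Eigenvalues]\label{growth}
There is no sequence $\rho\to\infty$ along which $\log Q(\rho t)=o(\rho^n)$ locally uniformly in $t>0$.
\end{proposition}

\begin{proof}
Suppose there is one. Write $D(\lambda,z)=\sum_ld_l(\lambda)z^l$. The $d_l$ are the elementary symmetric functions of the $F_j$, so
\begin{equation}\label{coeff}
\sum_l|d_l(\lambda)|t^l\leq\prod_j(1+t|F_j(\lambda)|),\qquad |d_l(\lambda)|\leq\Big(\sum_j|F_j(\lambda)|\Big)^l\leq e^{Cl|\lambda|}.
\end{equation}
With $c_1$ from Lemma \ref{shifts} and a large constant $C_2$, put
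$$W=\rho^4,\qquad l_1=\lfloor\tfrac12c_1\rho^{n-1}\rfloor,\qquad l_2=\lceil C_2\rho^{n-1}\rceil,\qquad \psi(\lambda)=\sum_{l_1<l\leq l_2}d_l(\lambda)W^l.$$
We apply Lemma \ref{cauchy} to $\psi(\rho\zeta)$ in the first quadrant. Write $u(\zeta)=\rho^{-n}\log|\psi(\rho\zeta)|$. Since $W^{l_2}=e^{o(\rho^n)}$, the second bound in \eqref{coeff} gives
\begin{equation}\label{linear}
u(\zeta)\leq C|\zeta|+o(1).
\end{equation}
This is assumption (1) of the lemma.

Next let $\lambda\in[\rho,2\rho]$. By Lemma \ref{shifts} and \eqref{modulus}, at least $c_1\rho^{n-1}$ of the factors of $D(\lambda,W)$ have modulus above $\rho^{5/2}$, and none has modulus below $1$. Thus
$$|D(\lambda,W)|\geq\rho^{\frac52c_1\rho^{n-1}}.$$
On the other hand, \eqref{coeff} with $t=1$ and with $t=e^\rho$ gives
$$\sum_{l\leq l_1}|d_l|W^l\leq\rho^{2c_1\rho^{n-1}}e^{C\rho^{n-2}},\qquad\sum_{l>l_2}|d_l|W^l\leq(We^{-\rho})^{l_2}e^{C\rho^n}\leq1,$$
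provided $C_2$ is large. Therefore $|\psi/D(\cdot,W)-1|\leq1/2$ on $[\rho,2\rho]$. Assumption (2) now follows from \eqref{logbound}.

We turn to \eqref{small}. By \eqref{coeff}, $|\psi|\leq W^{l_2}\prod(1+|F_j|)$. So $u\leq o(1)$ locally uniformly on the positive real axis, by Lemma \ref{shifts}, and on the positive imaginary axis, by our supposition. In the quarter disc of radius $L$, the harmonic measure of the arc at $\zeta$ is at most $C|\zeta|^2/L^2$. The maximum principle in the quarter annulus $\epsilon<|\zeta|<L$, with \eqref{linear} on the two arcs, gives
$$u(\zeta)\leq o(1)+C\epsilon+C|\zeta|^2/L .$$
As $\epsilon$ and $L$ are arbitrary, \eqref{small} holds. We conclude that $u\to0$ in $L^1_\loc$ of the quadrant.

However, for $\lambda_0\leq|\lambda|\leq\delta\rho$ we may take $t=e^{\delta\rho}$ in \eqref{coeff} and \eqref{upper}. This gives
$$|\psi(\lambda)|\leq(We^{-\delta\rho})^{l_1}e^{C(\delta\rho)^n}.$$
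Hence $u\leq-\frac12c_1\delta+C\delta^n+o(1)$ for $|\zeta|\leq\delta$. Since $n\geq2$, the constant on the right is negative for small $\delta$. This is a contradiction.
\end{proof}

\section{Resonances on Most Sheets}

By the two propositions above, a sheet $\Lambda_m$ can have few resonances only if some eigenvalues of $F$ lie very close to $-1/m$. There are not enough eigenvalues for this to happen on many sheets at once.

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose the first statement fails for some $\epsilon$. Then there are $\eta_k\to0$, $R_k\to\infty$, and sets $Z_k$ of more than $\epsilon R_k^{n-1}$ integers, such that
$$|m|\leq P_k:=e^{\eta_kR_k},\qquad\cN_m(R_k)\leq\eta_kR_k^n\qquad\text{for all }m\in Z_k.$$
Set $\rho_k=R_k\max(\eta_k^{1/2n},R_k^{-1/2})$ and drop the index $k$. Then
$$\rho\to\infty,\qquad\rho=o(R),\qquad\eta R^n=o(\rho^n),\qquad\log P=o(\rho).$$
Proposition \ref{few} applies to every selection of one integer from each $Z_k$. Hence
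\begin{equation}\label{allm}
\max_{m\in Z}\log|D(i\rho t,m)|\leq o(\rho^n)
\end{equation}
locally uniformly in $t>0$.

Let $t$ lie in a compact subset of $(0,\infty)$ and write $F_j=F_j(i\rho t)$. By \eqref{rank}, only $O(\rho^{n-1})$ indices satisfy $|F_j|\geq1/(2P)$. For each of them, at most one integer has distance less than $1/2$ from $-1/F_j$. Since $\#Z/\rho^{n-1}\to\infty$, some $m\in Z$ has distance at least $1/2$ from all these points. For this $m$ and these indices,
$$|1+mF_j|\geq\frac{|F_j|}2\geq\frac{1+|F_j|}{6P}.$$
For the remaining indices $|mF_j|\leq1/2$, and so $\log(1+|F_j|)\leq\log|1+mF_j|+3P|F_j|$. Summing and using \eqref{rank} once more,
$$\log Q(\rho t)\leq\log|D(i\rho t,m)|+C\rho^{n-1}\log(6P).$$
By \eqref{allm} the right side is at most $o(\rho^n)$, which contradicts Proposition \ref{growth}.

For large $A$, the region $|\arg\lambda|\leq A$ contains at least $A/2$ sheets. So \eqref{sharp} follows by taking $\epsilon=1/4$.
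\end{proof}

\section{Resonances on a Fixed Sheet}

We now keep the eigenvalues away from one given value $-1/m$, using the explicit form of $S_0$. At imaginary frequency $E(i\kappa)=\widetilde Ee^{i\pi\nu/2}$, where $\widetilde E\varphi_j=r^{-(n-2)/2}I_{\nu_j}(\kappa r)\varphi_j$ is real. Therefore
\begin{equation}\label{imag}
F(i\kappa)\ \text{ is unitarily equivalent to }\ -\pi S_0^{-1}M(\kappa),\qquad M(\kappa)=\widetilde E^*T(i\kappa)\widetilde E,
\end{equation}
and $M(\kappa)$ is self-adjoint. The use of signs and of monotonicity at imaginary frequency goes back to Lax and Phillips \cite{LP69}; see also \cite{Vas97,CH15}.

For $f\in L^2(S^{n-1})$, the function $\widetilde Ef$ extends to a solution of $(\Lap+\kappa^2)u=0$ on $\RR^n$. Let $v$ be the corresponding total field, defined by $u=v+(\Lap+\kappa^2)^{-1}Vv$. Then $(\Lap+\kappa^2+V)v=0$ and $Tu=Vv$, so
\begin{equation}\label{form}
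\Big|\langle Mf,f\rangle-\int V|v|^2\Big|\leq\kappa^{-2}\int V^2|v|^2.
\end{equation}

\begin{lemma}[Sign]\label{sign}
Under \emph{(O)}, $\pm M(\kappa)\geq0$ for large $\kappa$.
\end{lemma}

\begin{proof}
Choose a real $\chi\in C_c^\infty(\RR^n)$ equal to $1$ near $\overline U$, with $\nabla\chi$ supported where $\pm V\geq c$. The equation for $v$ gives
$$\int|\nabla(\chi v)|^2+(\kappa^2+V)\chi^2|v|^2=\int|\nabla\chi|^2|v|^2.$$
Hence $\int_U|v|^2\leq C\kappa^{-2}\int_{\RR^n\setminus U}|V||v|^2$. By \eqref{form},
$$\pm\langle Mf,f\rangle\geq(1-C\kappa^{-2})\int_{\RR^n\setminus U}|V||v|^2\geq0.\qedhere$$
\end{proof}

Under (J) the boundary $\partial\Omega$ is connected, so $q$ has one sign on it. Thus (O) holds with that sign, $U$ being $\Omega$ with a thin collar removed. In this case the scaling vector field gives more.

\begin{lemma}[Monotonicity]\label{monotone}
Under \emph{(J)}, the operator $\pm M(\kappa)/\kappa$ is nondecreasing for large $\kappa$.
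\end{lemma}

\begin{proof}
By scaling, $M(s\kappa)$ is the operator $M(\kappa)$ of the potential $V_s=s^{-2}V(\cdot/s)$. Let $v_s$ be the total field of $V_s$. The resolvent identity gives
$$\langle(M(s\kappa)-M(\kappa))f,f\rangle=\int(V_s-V)v\overline{v_s}.$$
As $s\to1$, the $V_s$ are uniformly bounded and tend to $V$ in $L^p$ for every $p<\infty$. So $v_s\to v$ locally uniformly, by elliptic regularity. Also $(V_s-V)/(s-1)$ is bounded in $L^1$. It follows that
\begin{equation}\label{virial}
\kappa\partial_\kappa\langle Mf,f\rangle=\int_{\partial\Omega}(x\cdot\mathbf n)q|v|^2-\int_\Omega(2q+x\cdot\nabla q)|v|^2.
\end{equation}

We claim that the boundary term dominates. Let $d\in C^\infty(\overline\Omega)$ be positive in $\Omega$ and equal to the distance to $\partial\Omega$ near $\partial\Omega$. Put $\xi=1-e^{-\kappa d}$. For large $\kappa$ we have $(\Lap+\kappa^2)\xi\geq c\kappa^2$ and $(\Lap+\kappa^2)|v|^2\leq0$ in $\Omega$. On the boundary, $\xi=0$ and $\partial_{\mathbf n}\xi=-\kappa$. Green's formula then gives
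$$c\kappa^2\int_\Omega|v|^2\leq\kappa\int_{\partial\Omega}|v|^2.$$
Combining this with \eqref{virial} and \eqref{form}, we find for large $\kappa$ that
$$\pm\kappa\partial_\kappa\langle Mf,f\rangle\geq(c\kappa-C)\int_\Omega|v|^2\geq\pm\langle Mf,f\rangle.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
It is enough to show that for each large $\kappa$ there is $\kappa'\in[\kappa,2\kappa]$ with
\begin{equation}\label{compare}
\log Q(\kappa)\leq\log|D(i\kappa',m)|+C\kappa^{n-1}.
\end{equation}
Indeed, suppose $\cN_m(R_k)=o(R_k^n)$ with $R_k\to\infty$. Choose $\rho_k\to\infty$ with $\rho_k=o(R_k)$ and $\cN_m(R_k)=o(\rho_k^n)$. Then Proposition \ref{few} and \eqref{compare} contradict Proposition \ref{growth}.

\emph{Case (1).} The eigenvalues of $\Pi M$ are real. Under (S) this is because $\Pi M$ is self-adjoint. Under (O), its nonzero eigenvalues are those of $\pm|M|^{1/2}\Pi|M|^{1/2}$, by Lemma \ref{sign}. Since $n$ is even, \eqref{S0} and \eqref{imag} show that the $F_j(i\kappa)$ are purely imaginary. Hence $|1+mF_j|\geq\max(1,|F_j|)$, and
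$$1+|F_j|\leq|1+mF_j|\,\big(1+\min(1,|F_j|)\big).$$
Now \eqref{rank} gives \eqref{compare} with $\kappa'=\kappa$.

\emph{Case (2).} Here $S_0=\pm\Pi$, and $M$ is semidefinite and commutes with $\Pi$. So $F(i\kappa)\geq0$ on one of the two eigenspaces of $\Pi$, the same one for all large $\kappa$. We restrict $F$ to that eigenspace. The zeros of the restricted determinant are among those of the full one, and $Q(\kappa)=D(i\kappa,1)$.

\emph{Case (3).} The nonzero $F_j(i\kappa)$ are the eigenvalues of the self-adjoint operator
$$Y(\kappa)=\pm\pi|M(\kappa)|^{1/2}\Pi|M(\kappa)|^{1/2},$$
with a fixed sign. Let $\kappa_1<\kappa_2$ be large. By Lemmas \ref{sign} and \ref{monotone}, there is a contraction $X$ with $|M(\kappa_1)/\kappa_1|^{1/2}=X|M(\kappa_2)/\kappa_2|^{1/2}$. Thus
$$Y(\kappa_1)/\kappa_1=X\big(Y(\kappa_2)/\kappa_2\big)X^*.$$
By the min-max principle, the moduli of the $j$-th positive and of the $j$-th negative eigenvalue of $Y(\kappa)/\kappa$ are nondecreasing in $\kappa$. In particular $Q$ is nondecreasing.

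Write the negative eigenvalues of $Y$ as $-\beta_j$, with $\beta_1\geq\beta_2\geq\cdots$, padding with zeros if necessary. Then
$$\log Q(\kappa')-\log|D(i\kappa',1)|=\sum_j\log\frac{1+\beta_j(\kappa')}{|1-\beta_j(\kappa')|}.$$
We integrate over $[\kappa,2\kappa]$ against $d\kappa'/\kappa'$. Since $\log\beta_j$ increases at least as fast as $\log\kappa'$, each term contributes at most $\int_\RR\log\coth(|y|/2)\,dy<\infty$. If $\beta_j(2\kappa)\leq1/2$, the term contributes at most $3\beta_j(2\kappa)$. By \eqref{rank}, the whole integral is $O(\kappa^{n-1})$. So the integrand is $O(\kappa^{n-1})$ at some $\kappa'\in[\kappa,2\kappa]$, and \eqref{compare} follows.
\end{proof}

\section{Weyl Law for Radial Potentials}

We return to a general cone $C(N)$, with $V$ and $a$ as in Theorem \ref{thm3}. The problem splits into modes, and from now on $\nu\geq0$ denotes a number. Let $G_\nu(\lambda)$ be the operator on $L^2((0,a),r\,dr)$ with kernel $\frac{i\pi}2J_\nu(\lambda r_<)H^{(1)}_\nu(\lambda r_>)$.

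The function $h$ of \eqref{defh} is even and continuous on $\CC\setminus\{0\}$. It vanishes on the rays $\pm[1,\infty)$, and it is harmonic on the complement $O$ of these rays and the origin. Moreover,
\begin{gather*}
h=\log|z|+O(1)\ \text{ near }0,\qquad h=|\Im z|+O(1)\ \text{ near }\infty,\\
h=O(|z-1|^{3/2})\ \text{ near }1.
\end{gather*}
Finally $h(tz)$ is nondecreasing in $t>0$, since $t\partial_th(tz)=\Re\sqrt{1-t^2z^2}$.

\begin{lemma}[Bessel Functions of Large Order]\label{bessel}
Let $\nu>0$.
\begin{enumerate}
\item $|J_\nu(\nu z)|\leq e^{\nu h(z)}$ for all $z\neq0$.
\item If $\chi$ is continuous on $(0,\infty)$ and $y^{1/2}\chi(y)$ is bounded, then as $\nu\to\infty$,
$$\nu\int_0^\infty J_\nu(\nu y)^2\chi(y)\,dy\longrightarrow\frac1\pi\int_1^\infty\frac{\chi(y)}{\sqrt{y^2-1}}\,dy.$$
\item For $\nu\geq1$, the kernel of $G_\nu(\lambda)$ is $O(\nu^{-1/2})$, uniformly in $r,r'$ and $0\leq\arg\lambda\leq\pi$.
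\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Kapteyn's inequality. The function $\nu^{-1}\log|J_\nu(\nu z)|-h(z)$ is subharmonic and bounded above on $O$. It is nonpositive on the two rays, because $|J_\nu|\leq1$ on $\RR$. The maximum principle applies.

For (2), the Weber--Schafheitlin integral \cite[10.22.57]{DLMF} gives, when $\Re s=1/2$,
$$\nu\int_0^\infty J_\nu(\nu y)^2y^{-s}dy=\frac{\Gamma(s)}{2^s\Gamma(\frac{1+s}2)^2}\,\frac{\nu^s\Gamma(\nu+\frac{1-s}2)}{\Gamma(\nu+\frac{1+s}2)}\longrightarrow\frac{\Gamma(s)}{2^s\Gamma(\frac{1+s}2)^2}=\frac1\pi\int_1^\infty\frac{y^{-s}\,dy}{\sqrt{y^2-1}}.$$
We conclude by L\'evy's continuity theorem in the variable $\log y$.

For (3), Weber's formula \cite[10.22.67]{DLMF} shows that the Schr\"odinger propagator on the mode $\nu$ has a kernel of modulus $(2|t|)^{-1}|J_\nu(rr'/2|t|)|$. When $\Im\lambda^2\neq0$, the resolvent is its Fourier--Laplace transform over a half line. So the kernel of $G_\nu$ is bounded by $\frac12\int_0^\infty|J_\nu(x)|x^{-1}dx$, and by continuity this holds on the closed physical sheet. The part $x\leq\nu/4$ of the integral is exponentially small, since $|J_\nu(x)|\leq(ex/2\nu)^\nu$. The rest is $O(\nu^{-1/2})$, by the Cauchy--Schwarz inequality and the last display at $s=1/2$.
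\end{proof}

Let $\cF_\nu(\lambda)=\det(I+VG_\nu(\lambda))$, which is holomorphic on $\Lambda$. By Lemma \ref{bessel}(3) and Hadamard's inequality, $\cF_\nu=1+O(\nu^{-1/2})$ on the closed physical sheet. There, for large $\nu$, the operator $F$ acts on the mode $\nu$ as the scalar
$$F_\nu(\lambda)=-i\pi\int_0^aJ_\nu(\lambda r)\big[(I+VG_\nu(\lambda))^{-1}VJ_\nu(\lambda\,\cdot)\big](r)\,r\,dr.$$
Lemma \ref{bessel}(1) and the monotonicity of $h$ give
\begin{equation}\label{Fbound}
|F_\nu(\nu z/a)|\leq Ce^{2\nu h(z)},\qquad\Im z\geq0.
\end{equation}
Taking imaginary parts on the diagonal in Lemma \ref{bessel}(3), we see that $|J_\nu|^2=O(\nu^{-1/2})$ on $\RR$. So $F_\nu=O(\nu^{-1/2})$ on the real axis.

Set $f_\nu(\lambda)=\cF_\nu(e^{i\pi}\lambda)-\cF_\nu(\lambda)$. By \eqref{factor}, $f_\nu=\cF_\nu F_\nu$ on the physical sheet, and
\begin{equation}\label{jost}
\cF_\nu(e^{im\pi}\lambda)=\cF_\nu(\lambda)+w_m(\nu)f_\nu(\lambda).
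\end{equation}
Comparing $m=1$ with $m=2$ shows that $f_\nu(e^{i\pi}\lambda)=e^{2\pi i\nu}f_\nu(\lambda)$. Therefore
$$u_\nu(z)=\frac1{2\nu}\log|f_\nu(\nu z/a)|$$
is an even subharmonic function on $\CC\setminus\{0\}$, and $u_\nu\leq h+C/\nu$. We now show that this bound is attained, however $V$ behaves at the edge of its support.

\begin{proposition}[Size of a Single Mode]\label{mode}
As $\nu\to\infty$, $u_\nu\to h$ in $L^1_\loc(\CC\setminus\{0\})$.
\end{proposition}

\begin{proof}
Let $p\in[a/2,a]$. Lemma \ref{bessel}(2) gives $\int_0^aJ_\nu(\nu r/p)^2r\,dr\leq C/\nu$. Hence, uniformly in $p$,
$$\nu F_\nu(\nu/p)=-i\pi\nu\int_0^aV(r)J_\nu(\nu r/p)^2r\,dr+o(1).$$
Integrate against $\chi\in C_c((a/2,a))$ and apply Lemma \ref{bessel}(2) in the variable $y=r/p$. The region $r\leq a/8$ contributes an exponentially small amount, and dominated convergence applies elsewhere. We obtain
$$\int\chi(p)\,\nu F_\nu(\nu/p)\,dp\longrightarrow-i\int\chi(p)\,p\,\mathcal AV(p)\,dp,\qquad\mathcal AV(p)=\int_p^a\frac{V(r)\,r\,dr}{\sqrt{r^2-p^2}}.$$
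Abel's identity $\mathcal A\mathcal AV(p)=\frac\pi2\int_p^aV(r)r\,dr$ and the definition of $a$ show that $\mathcal AV$ does not vanish identically on any interval ending at $a$. Consequently, for every $\delta>0$ there is $c_\delta>0$ such that, for all large $\nu$,
\begin{equation}\label{edge}
\sup_{1\leq z\leq1+\delta}|F_\nu(\nu z/a)|\geq c_\delta/\nu .
\end{equation}

Thus every sequence $\nu\to\infty$ has a subsequence along which $u_\nu$ converges in $L^1_\loc$ to a subharmonic function $u\leq h$. By \eqref{edge} and \eqref{hartogs}, $\sup_{[1,1+\delta]}u\geq0$ for every $\delta$. Upper semicontinuity then gives $u(1)\geq0$.

The function $h-u$ is nonnegative and superharmonic on the connected set $O$. Suppose it is not identically zero, so that it is positive. The map $\zeta=\sqrt{1-z}$ takes $O\cap\{|z-1|<1/2\}$ onto a half disc. Comparison with the Green function of the half disc gives
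$$h-u\geq c\Re\sqrt{1-z}\qquad\text{near }z=1.$$
The mean of $u$ over $|z-1|=\epsilon$ is then at most $C\epsilon^{3/2}-c'\epsilon^{1/2}$. This is negative for small $\epsilon$, which contradicts $u(1)\geq0$. Hence $u=h$ on $O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
In all the cases considered, $|w_m(\nu_j)|=|m|\geq1$. Let $\nu$ run through the large $\nu_j$. Put $g_\nu(z)=1+w_m(\nu)F_\nu(\nu z/a)$, and let $n_\nu(t)$ be the number of its zeros with $\Im z>0$ and $|z|\leq t$. We have $|g_\nu-1|\leq1/2$ on the real axis. The same holds for $|z|\leq1/4$, by \eqref{Fbound} and the fact that $h\leq-1$ there. So the argument principle gives
\begin{equation}\label{jensen}
H_\nu(t):=\frac1\nu\int_0^t\frac{n_\nu(s)}s\,ds=\frac1{2\pi\nu}\int_0^\pi\log|g_\nu(te^{i\theta})|\,d\theta+O\Big(\frac{\log(2+t)}\nu\Big).
\end{equation}
In particular $H_\nu(t)=0$ for $t\leq1/4$, and $H_\nu(t)\leq Ct$ for all $t$.

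Since $h\neq0$ almost everywhere, Proposition \ref{mode} shows that $(2\nu)^{-1}\log|g_\nu|\to h_+$ locally in measure on the upper half plane. The convergence also holds in $L^1$ on every half annulus. Indeed, by \eqref{jost} the functions $(2\nu)^{-1}\log|\cF_\nu(e^{im\pi}\nu z/a)|$ are subharmonic on $\Lambda$ and locally uniformly bounded above, and they tend to zero on one sheet. So they are precompact in $L^1_\loc(\Lambda)$. On $\Lambda_0$ they differ from $(2\nu)^{-1}\log|g_\nu|$ by $o(1)$. It follows from \eqref{jensen} that
$$H_\nu(t)\longrightarrow H(t):=\frac1\pi\int_0^\pi h_+(te^{i\theta})\,d\theta$$
in $L^1_\loc(0,\infty)$. The convergence is locally uniform, because $H_\nu$ is monotone and $H$ is continuous.

Finitely many low modes remain. For fixed $\nu$, the standard bounds for Bessel functions show that the kernel of $G_\nu(\lambda)$ is $O(|\lambda|^{-1}(rr')^{-1/2})$ on the closed physical sheet. Hence $|F_\nu(\lambda)|\leq C|\lambda|^{-1}e^{2a\Im\lambda}$ for large $|\lambda|$. By the argument principle again, such a mode contributes $O(R)$ to $\int_1^R\cN_m(s)s^{-1}ds$. Altogether,
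$$\int_1^R\frac{\cN_m(s)}s\,ds=\sum_{\nu_j\text{ large}}\nu_jH_{\nu_j}(aR/\nu_j)+O(R).$$
Only the modes with $\nu_j\leq4aR$ contribute, and those with $\nu_j\leq\epsilon R$ contribute $O(\epsilon^{n-1}R^n)$. By Weyl's law on $N$, $\#\{j:\nu_j\leq x\}\sim c_Nx^{n-1}$. Therefore
$$\int_1^R\frac{\cN_m(s)}s\,ds\sim(n-1)c_N\int_0^\infty x^{n-1}H(aR/x)\,dx=\frac{(n-1)c_N}\pi(aR)^n\int_{\Im z>0}\frac{h_+(z)}{|z|^{n+2}}\,dx\,dy.$$
Since $\cN_m$ is nondecreasing, this asymptotic relation may be differentiated, which proves the theorem.
\end{proof}

\end{document}
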